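# Degenerating projective manifolds and spectral convergence of the Hodge–Kodaira Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_s$ be a family of $m$-dimensional projective manifolds that degenerates to a singular variety $X_0$, with the metrics induced by an ambient Kähler metric. Let $\sigma$ be the dimension of the set where the family is not semistable. We prove that every eigenvalue of the Hodge–Kodaira Laplacian on $(p,q)$-forms converges when $|p+q-m|>\sigma$, and we identify the limit. The identification fails at the boundary of this range. If $\sigma\le 0$, in particular for semistable degenerations and for smoothings of arbitrary isolated singularities, the spectrum converges in every bidegree. In general the limit is not the spectrum of the regular part of $X_0$: each $(l+1)$-fold intersection of components contributes $l+1$ copies of its own spectrum, with shifted bidegrees.

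**Keywords:** degeneration, Hodge–Kodaira Laplacian, spectral convergence, normal crossings, isolated singularities, Friedrichs extension.

**Mathematics subject classification:** 58J50, 32W05, 32S30, 14D06.

## Introduction

The Fubini–Study metric is incomplete on the regular part of a singular projective variety, so the Laplacian may have many self-adjoint extensions there. Their spectral theory has been studied since [CGM]. We refer to [LT] for functions, to [PS] and [GL] for isolated singularities, and to [Be1] for the canonical bundle. When the variety is a limit of smooth ones, a second question arises: does the spectrum of the smooth varieties converge, and to what?

For functions, convergence was proved by Ji and Wentworth [JW] for stable curves and by Yoshikawa [Yo] in general. The limit is the spectrum of the regular part of the limiting fibre. Dai and Yoshikawa [DY] and Cao [Ca] recently found the rate of the eigenvalues that tend to zero.

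For forms, the results known to us assume either a conical model for the degeneration, as in [AT], or a fixed complex structure and the bidegree $(m,0)$, as in [Be2]. The methods behind [LT] and [Yo] are scalar, and the comparison of norms used in [Be1] and [Be2] is special to $(m,q)$-forms. Moreover, eigenforms with bounded eigenvalues can concentrate on the singular set.

The aim of this paper is to prove convergence for forms, including mixed bidegrees. We work in the following setting.

**Definition 0.1.** A *degeneration* of dimension $m$ consists of a reduced complex space $\mathcal X$ of pure dimension $m+1$, a finite holomorphic map $F=(f,s):\mathcal X\to\mathbb{CP}^N\times\mathbb D$, and an algebraic set $S\subset f(X_0)$ of dimension $\sigma<m$. Here $X_s$ denotes the fibre over $s\in\mathbb D$, and $\sigma=-1$ if $S$ is empty. With $\Sigma=X_0\cap f^{-1}(S)$ we require:

1. $U=\mathcal X\setminus\Sigma$ is smooth, $F|_U$ is an immersion, and $s$ is a submersion outside $X_0$.
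2. The divisor of $s$ on $U$ is a reduced normal crossing divisor $\sum_jD_j$ with smooth $D_j$.

Nothing is assumed along $\Sigma$. Every one-parameter projective degeneration takes this form after a base change and a normalization, as in [Yo]. The family is *semistable* if $\Sigma=\emptyset$.

Fix a Kähler form $\Omega$ on $\mathbb{CP}^N\times\mathbb D$. It induces Kähler metrics on the fibres $X_s$, $s\ne0$, and on the possibly noncompact manifolds $D_J=\bigcap_{j\in J}D_j$. Let $\lambda_1^{p,q}(s)\le\lambda_2^{p,q}(s)\le\cdots$ be the eigenvalues of $\Delta_{\overline\partial,p,q}$ on $X_s$, with multiplicity and including zero. Writing $\mathcal F$ for the Friedrichs extension, define
$$
\Delta_0^{p,q}=\bigoplus_{J\neq\emptyset}\ \bigoplus_{\substack{a,b\ge0\\ a+b=|J|-1}}\Delta^{\mathcal F}_{\overline\partial,\,p-a,\,q-b}(D_J).\tag{0.1}
$$

**Theorem 0.1.** *Assume $|p+q-m|>\sigma$. Then $\Delta_0^{p,q}$ has discrete spectrum $\lambda_1^{p,q}(0)\le\lambda_2^{p,q}(0)\le\cdots$, and*
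$$
\lim_{s\to0}\lambda_j^{p,q}(s)=\lambda_j^{p,q}(0)\qquad\text{for every }j.
$$
*The extensions in (0.1) coincide with the relative ones if $p+q<m-\sigma$, and with the absolute ones if $p+q>m+\sigma$.*

For $p=q=0$ this is Yoshikawa's theorem. For a semistable family it covers every bidegree. For instance, if $X_0$ has two components meeting along $D$, the limit consists of the $(p,q)$-spectra of the components together with the $(p-1,q)$- and $(p,q-1)$-spectra of $D$.

When $\Sigma$ is finite, only the middle degree is left, and there the limit is described by the boundary condition of Pardon and Stern [PS]. On $D_J$ take $\overline\partial_{\min}$ on forms of degree less than $\dim D_J$, and $\overline\partial_{\max}$ in the other degrees. Let $\widehat\Delta_0^{p,q}$ be the sum (0.1) formed with the Laplacians of these complexes.

**Theorem 0.2.** *Assume that $\Sigma$ is finite. For every $(p,q)$ and every $j$, the eigenvalue $\lambda_j^{p,q}(s)$ converges as $s\to0$. The positive limits, with multiplicity, form the positive spectrum of $\widehat\Delta_0^{p,q}$.*

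The paper is organized as follows. The first section collects background material. The second proves an estimate that is uniform over all complex submanifolds and takes the place of the pointwise bounds available for eigenfunctions.

**Theorem 0.3.** *Let $P$ be a Kähler manifold, $K\subset P$ a compact set, $m\in\mathbb N$ and $R>0$. There is a constant $C$ with the following property. Let $X$ be a compact $m$-dimensional complex manifold, holomorphically immersed in $P$ and carrying the induced metric. Let $u$ be a $k$-form on $X$, $k\le m$, which is a sum of eigenforms with eigenvalues at most $R$. Then*
$$
\int_{X\cap B(x,r)}|u|^2\le C\,r^{2(m-k)}\|u\|^2\qquad\text{for all }x\in K,\ r>0.
$$

The third section constructs forms on $X_s$ that concentrate along the $D_J$, and uses them to define weak limits. The fourth proves the main theorems. Its central step is a compensated compactness statement, proved by induction on $m$. Below the middle degree it follows by slicing with hyperplanes, and in the middle degree from the Euler characteristic. The fifth section gives applications.

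Several ideas come from earlier work. Theorem 0.3 combines the identity of Donnelly and Fefferman [DF], used at isolated singularities in [PS], with a monotonicity argument in the style of [Pr]. The forms of Section 3 are modelled on Whitney forms [Wh], and the sum (0.1) has the shape of Steenbrink's weight complex [St]. Compensated compactness goes back to Murat and Tartar [Mu]. Proposition 1.2 is a case of the slicing theory of normal currents [FF].

We do not settle the degrees $|p+q-m|\le\sigma$ when $\sigma\ge1$, and we prove no rate of convergence.

## 1. Background material

On a Kähler manifold of dimension $m$ we write $\Delta=\Delta_{\overline\partial}=\Delta_\partial=\frac12(dd^*+d^*d)$. We denote by $L$ the wedge product with the Kähler form and by $\Lambda$ its adjoint. We use the following facts from [De, Ch. VI]. One has $[\Lambda,L]=m-k$ on $k$-forms, and
$$
[\overline\partial^*,L]=i\partial,\quad[\partial^*,L]=-i\overline\partial,\quad[\Lambda,\overline\partial]=-i\partial^*,\quad[\Lambda,\partial]=i\overline\partial^*.\tag{1.1}
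$$
A $k$-form $u$ with $k\le m$ is primitive if and only if $L^{m-k+1}u=0$. For $u$ primitive of type $(p,q)$, Weil's formula says that $*L^ru=c\,L^{m-k-r}u$, where $c$ depends only on $m,p,q,r$.

On a noncompact manifold, with $\overline\partial^{\,t}$ the formal adjoint, the relative and absolute extensions are
$$
\Delta_{\rm rel}=\overline\partial_{\min}\overline\partial^{\,t}_{\max}+\overline\partial^{\,t}_{\max}\overline\partial_{\min},\qquad
\Delta_{\rm abs}=\overline\partial_{\max}\overline\partial^{\,t}_{\min}+\overline\partial^{\,t}_{\min}\overline\partial_{\max}.
$$
The map $u\mapsto *\bar u$ exchanges them and commutes with $\Delta^{\mathcal F}$; see [BL] and [Be1].

On a compact Kähler manifold let $E_R$ be the span of the eigenforms with eigenvalue at most $R$, and let $P_R$ be the orthogonal projection onto it. The operators $\partial,\overline\partial,\partial^*,\overline\partial^*,L,\Lambda,*$ preserve $E_R$, and so do the projections onto types and Lefschetz components. Their norms on $E_R$ are bounded in terms of $m$ and $R$. We put $\|a\|_d=\|a\|+\|da\|$.

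**Proposition 1.1.** *For smooth forms $a,b$ of complementary degrees on a compact Kähler manifold,*
$$
\Big|\int(a-P_Ra)\wedge b\Big|\le R^{-1/2}\|a\|_d\|b\|_d.
$$

*Proof.* Put $a'=a-P_Ra$. Then $a'=dc+e$, where $c=\frac12d^*\Delta^{-1}a'$ and $e=\frac12d^*\Delta^{-1}da'$. We have $\|c\|\le R^{-1/2}\|a\|$ and $\|e\|\le R^{-1/2}\|da\|$. Now apply Stokes' theorem to $\int dc\wedge b$. ∎

Let $dH$ be the invariant probability measure on the hyperplanes of $\mathbb{CP}^N$. Normalize the Fubini–Study form by $\omega=\int[H]\,dH$. For a compact $m$-dimensional immersed complex submanifold $X$ with the induced metric, Crofton's formula gives
$$
\int\Big(\int_{X\cap H}\xi\Big)dH=\int_X\xi\wedge\omega,\qquad\int\big\|a|_{X\cap H}\big\|^2dH\le C\|a\|^2.\tag{1.2}
$$

**Proposition 1.2.** *Let $X_n$ be such submanifolds, and let $\xi_n$ be smooth $(2m-2)$-forms on them with $\|\xi_n\|_{L^1}+\|d\xi_n\|_{L^1}$ bounded. Put $\Phi_n(H)=\int_{X_n\cap H}\xi_n$. Then $\{\Phi_n\}$ is relatively compact in $L^1(dH)$. If $\int\xi_n\wedge\theta\to0$ for every smooth $2$-form $\theta$ on $\mathbb{CP}^N$, then $\Phi_n\to0$ in $L^1(dH)$.*

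*Proof.* Let $h=|\ell|^2/|z|^2$, where $\ell$ is a linear form of norm one defining $H$. Put $\theta_{H,\epsilon}=\omega+dd^c\log(h+\epsilon^2)$. By the Poincaré–Lelong formula, $[H]-\theta_{H,\epsilon}=d\gamma$, where
$$
\gamma=d^c\log\frac h{h+\epsilon^2},\qquad|\gamma|\le\frac{C\epsilon^2}{\sqrt h\,(h+\epsilon^2)}.
$$
At a fixed point of $\mathbb{CP}^N$, the law of $h$ under $dH$ has a bounded density. Hence $\int|\gamma|\,dH\le C\epsilon$ at every point. It follows that $\Phi_n$ is within $C\epsilon$, in $L^1(dH)$, of the function $H\mapsto\int\xi_n\wedge\theta_{H,\epsilon}$. For fixed $\epsilon$ these functions are bounded and equicontinuous. Under the last hypothesis they tend to zero. ∎

## 2. A monotonicity estimate for eigenforms

**Proposition 2.1.** *Let $u$ be a primitive form and $\varphi$ a real function on a compact Kähler manifold. Put $A=\partial^*\partial-\overline\partial\,\overline\partial^*=\overline\partial^*\overline\partial-\partial\partial^*$. Then*
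$$
\int\langle[\Lambda,i\partial\overline\partial\varphi]u,u\rangle=\int\varphi\Big(|\partial u|^2+|\overline\partial u|^2-|\partial^*u|^2-|\overline\partial^*u|^2-2\operatorname{Re}\langle Au,u\rangle\Big).
$$

*Proof.* Since $\Lambda u=0$, the left side is the $L^2$ product of $i\partial\overline\partial\varphi\wedge u$ with $Lu$. We have
$$
i\partial\overline\partial\varphi\wedge u=i\partial\overline\partial(\varphi u)-i\partial(\varphi\overline\partial u)+i\overline\partial(\varphi\partial u)-i\varphi\overline\partial\partial u.
$$
By (1.1),
$$
\partial^*Lu=L\partial^*u-i\overline\partial u,\qquad\overline\partial^*Lu=L\overline\partial^*u+i\partial u,\qquad\overline\partial^*\partial^*Lu=L\overline\partial^*\partial^*u-iAu,
$$
$$
\Lambda\overline\partial u=-i\partial^*u,\qquad\Lambda\partial u=i\overline\partial^*u,\qquad\Lambda\overline\partial\partial u=-iAu.
$$
So the four terms, paired with $Lu$, give the integrals of $\varphi$ times
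$$
-\langle u,Au\rangle,\qquad|\overline\partial u|^2-|\partial^*u|^2,\qquad|\partial u|^2-|\overline\partial^*u|^2,\qquad-\langle Au,u\rangle.\qquad∎
$$

*Proof of Theorem 0.3.* Near $x$ choose normal coordinates and a Kähler potential $\rho=|z|^2+O(|z|^3)$, uniformly for $x\in K$. On $X\cap\{\rho<t_0\}$ we have $|\partial\rho|^2\le\rho(1+C\sqrt\rho)$, because restriction does not increase norms.

Let $u\in E_R$ be primitive of degree $k$, and put
$$
M(t)=\int_{\rho<t}|u|^2,\qquad Q(t)=\int_{\rho<t}\big(|\partial^*u|^2+|\overline\partial^*u|^2+|Au|^2+|u|^2\big).
$$
For $0\le g\in C_c^\infty(0,t_0)$ take $\varphi=\psi(\rho)$, where $\psi(\rho)=\int g(t)(t-\rho)_+\,dt$. The eigenvalues of $[\Lambda,i\partial\rho\wedge\overline\partial\rho]$ are $0$ and $\pm|\partial\rho|^2$. Hence
$$
\langle[\Lambda,i\partial\overline\partial\varphi]u,u\rangle\le\big((m-k)\psi'(\rho)+g(\rho)|\partial\rho|^2\big)|u|^2.
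$$
In Proposition 2.1 we discard the nonnegative terms $|\partial u|^2$ and $|\overline\partial u|^2$. We obtain, in the sense of distributions,
$$
t(1+C\sqrt t)\,M'\ge(m-k)M-tQ.
$$
Therefore $\big(t^{k-m}e^{C'\sqrt t}M\big)'\ge-C''t^{k-m}Q$, and so
$$
M(t)\le Ct^{m-k}\Big(\|u\|^2+\int_t^{t_0}\tau^{k-m}Q(\tau)\,d\tau\Big).\tag{2.1}
$$

For $\beta\ge0$ consider the following assertion: every $v\in E_R$ of degree $k\le m$ satisfies
$$
\int_{\rho<t}|v|^2\le Ct^{\min(\beta,\,m-k)}\|v\|^2.
$$
It holds for $\beta=0$. Assume it for $\beta$. The forms that occur in $Q$ lie in $E_R$ and have degree at most $k$, so $Q(t)\le Ct^{\min(\beta,m-k)}\|u\|^2$. Then (2.1) gives the assertion for $\beta+\frac12$ and primitive forms. A general form is a sum $\sum L^ru_r$ with primitive $u_r\in E_R$ of degree at most $k$, so the assertion holds for it too. After $2m$ steps we reach $\beta=m$. ∎

Return now to a degeneration. Let $\delta$ be the distance from $S\times\{0\}$ in $\mathbb{CP}^N\times\mathbb D$, pulled back to $\mathcal X$. The set $S$ can be covered by $Cr^{-2\sigma}$ balls of radius $r$, which gives the next statement.

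**Corollary 2.1.** *Let $\Sigma\neq\emptyset$ and $k\le m-\sigma-1$. Every $k$-form $u\in E_R$ on $X_s$ satisfies $\int_{\delta<r}|u|^2\le Cr^2\|u\|^2$, with $C$ independent of $s$ and $r$.*

## 3. Normal crossings and weak limits

We first describe the space on which limits live. Let $\mathbb T=\mathbb C/(\mathbb Z+i\mathbb Z)$, with its flat metric. On $\mathbb T^l$ consider the forms
$$
e(x,y)=\bigwedge_{r=1}^l(x\,d\zeta_r+y\,d\bar\zeta_r),\qquad(x,y)\in\mathbb C^2.
$$
They span a space $V_l$ that has one basis vector of each type $(a,b)$ with $a+b=l$. The Kähler form of $\mathbb T^l$ annihilates $V_l$, so $V_l$ consists of primitive forms. It is stable under conjugation and under $*$, and the wedge pairing is nondegenerate on it.

We always write $l=|J|-1$. Put
$$
M_0=\bigsqcup_J\mathbb T^l\times D_J,\qquad\mathcal A=\bigoplus_JV_l\otimes\Omega^\bullet(D_J)\subset\Omega^\bullet(M_0).
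$$
The manifold $M_0$ is Kähler of pure dimension $m$. The subspace $\mathcal A$ is stable under $d,L,\Lambda,*$, conjugation and the type projections. On it, $L$ is the wedge product with $\Omega|_{D_J}$. Let $\mathcal A_c$ be its compactly supported part. The Friedrichs extension of $\Delta$ on $\mathcal A_c^{p,q}$ is the operator $\Delta_0^{p,q}$.

The bundle $\bigotimes_j\mathcal O(D_j)$ is trivialized by $s$. We can therefore choose Hermitian metrics on the bundles $\mathcal O(D_j)$ over $U$ such that the logarithms $g_j$ of the squared norms of their canonical sections satisfy $\sum_jg_j=\log|s|^2$. On $X_s$ put
$$
T=-\log|s|^2,\qquad\tau_j=-g_j/T,\qquad\text{so that}\quad\sum_j\tau_j=1.
$$
Let $\vartheta=x\partial+y\overline\partial$ and $\vartheta\tau_I=\bigwedge_{j\in I}\vartheta\tau_j$. The expression
$$
W(h_0,\dots,h_l)=\sum_{r=0}^l(-1)^rh_r\,\vartheta h_0\wedge\cdots\wedge\widehat{\vartheta h_r}\wedge\cdots\wedge\vartheta h_l
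$$
is multilinear and alternating in the functions $h_r$. For $J=\{j_0<\dots<j_l\}$ let $W_J=W(\tau_{j_0},\dots,\tau_{j_l})$. Comparing coefficients in $(x,y)$, we define a linear map $w_J:V_l\to\Omega^l(X_s)$ by
$$
w_J\big(e(x,y)\big)=(l!/\pi^l)^{1/2}\,T^{l/2}\,W_J.
$$
It preserves types and commutes with conjugation.

**Proposition 3.1.** *Let $Z\subset U$ be compact, and let $\eta$ be a smooth form on $U$ supported in $Z$. Let $e\in V_l$ and $e'\in V_{l'}$. As $s\to0$:*

1. *$\limsup\|w_J(e)\wedge\eta\|\le C_{Z,e}\sup_{D_J}|\eta|$, where $|\eta|$ is the norm as a form on $U$.*
2. *$\|dw_J(e)\|_{L^2(X_s\cap Z)}\to0$.*
3. *$\int_{X_s}w_J(e)\wedge w_{J'}(e')\wedge\eta$ tends to $\int_{\mathbb T^l\times D_J}e\wedge e'\wedge\eta$ if $J=J'$, and to $0$ otherwise.*

*Proof.* We may take $e=e(x,y)$ and $e'=e(x',y')$. We may also work in a relatively compact chart $((z_j)_{j\in K},z')$ in which $|z_j|<1$, $D_j=\{z_j=0\}$ for $j\in K$, and $s=\prod_{j\in K}z_j$. There $g_j-\log|z_j|^2$ is smooth for $j\in K$, and $g_j$ is smooth for $j\notin K$.

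Divide $X_s$ into the regions $U_i$ on which $\tau_i$ is the largest of the $\tau_j$, with ties assigned arbitrarily. For small $s$ only the indices $i\in K$ occur. On $U_i$ we have $|z_i|\le C|z_j|$ for all $j\in K$. Hence $U_i$ is a graph with bounded gradient over the coordinates other than $z_i$, and $z_i\to0$ uniformly on it.

For $j\in K$ we have $|s|\le|z_j|<1$ and $|\vartheta\tau_j|\le C/(T|z_j|)$. Integrating one variable at a time, we find for $i\notin I$ and $j\notin I\cup\{i\}$
$$
\|\vartheta\tau_I\|^2_{L^2(U_i)}\le CT^{-|I|},\qquad\|\tau_j\,\vartheta\tau_I\|^2_{L^2(U_i)}\le CT^{-|I|-2}.\tag{3.1}
$$
The first bound also holds when $i\in I$, because $\vartheta\tau_i=-\sum_{j\ne i}\vartheta\tau_j$.

If $i\notin J$, the second bound applies to every term of $W_J$. If $i\in J$, substitute $\tau_i=1-\sum_{j\neq i}\tau_j$ in $W_J$. This gives $\pm\vartheta\tau_{J\setminus i}$ plus forms $\pm W_{J''}$ with $i\notin J''$. So, up to an error $O(T^{-l/2-1})$ in $L^2(U_i)$,
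$$
W_J=\pm\vartheta\tau_{J\setminus i}\ \text{ if }i\in J,\qquad W_J=0\ \text{ if }i\notin J.\tag{3.2}
$$
In particular $w_J(e)$ is bounded in $L^2$. Outside a fixed neighbourhood of $D_J$, one of the factors $\vartheta\tau_j$ with $j\in J\setminus i$ is $O(1/T)$, and the first bound in (3.1) improves by a factor $1/T$. This proves (1).

For (2), note that
$$
\sum_r(-1)^rd\tau_{j_r}\wedge\vartheta\tau_{J\setminus j_r}=\Big(\frac{\partial}{\partial x}+\frac{\partial}{\partial y}\Big)\vartheta\tau_J.
$$
The right side is $O(T^{-(l+1)/2})$ in $L^2$, by (3.1) applied to the coefficients of the polynomial $\vartheta\tau_J$. Each remaining term of $dW_J$ is the product of a bounded function, a form $d\vartheta\tau_j=O(1/T)$, and a form $\vartheta\tau_I$ with $|I|=l-1$. It therefore satisfies the same bound. Hence $\|dw_J(e)\|=O(T^{-1/2})$.

For (3), by (3.2) only the regions $U_i$ with $i\in J\cap J'$ contribute. The function $1/|z|$ is integrable on the disc. So for $J\ne J'$ their contribution is $O(T^{|J\cap J'|-1-(l+l')/2})$, which tends to zero.

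Now let $J=J'$. By (1) we may assume $J\subset K$. Replacing $g_j$ by $\log|z_j|^2$ changes the integral by $O(T^{-1/2})$. After this replacement, with $\vartheta'=x'\partial+y'\overline\partial$,
$$
\vartheta\tau_{J\setminus i}\wedge\vartheta'\tau_{J\setminus i}=(-1)^{l(l-1)/2}(xy'-yx')^l\bigwedge_{j\in J\setminus i}\partial\tau_j\wedge\overline\partial\tau_j.
$$
The form $e\wedge e'$ is given by the same formula, with $d\zeta_r\wedge d\bar\zeta_r$ in place of $\partial\tau_j\wedge\overline\partial\tau_j$. As a measure, $T\sqrt{-1}\,\partial\tau_j\wedge\overline\partial\tau_j$ equals $d\tau_j\,d\arg z_j$.

Use as variables $\tau_j$ and $\arg z_j$ for $j\in J\setminus i$, together with the coordinates of $D_J$. For almost every value of these variables, $z_j\to0$ for $j\in J$ and $z_i/z_j\to0$ for $j\in K\setminus J$. So only $\eta|_{D_J}$ survives in the limit. The region $U_i$ becomes the part of the simplex $\{\tau_j\ge0,\ \sum_{J}\tau_j=1\}$ on which $\tau_i$ is largest. As $i$ runs over $J$, these parts fill the simplex, whose volume is $1/l!$.

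By dominated convergence, the normal variables contribute the factor $(l!/\pi^l)(2\pi)^l/l!=2^l$. This equals $\int_{\mathbb T^l}\bigwedge_r\sqrt{-1}\,d\zeta_r\wedge d\bar\zeta_r$, which proves (3). ∎

**Definition 3.1.** Let $s_n\to0$, $s_n\neq0$. A sequence $v=(v_n)$ of smooth $k$-forms on $X_{s_n}$ is *admissible* if $\|v_n\|_d$ is bounded. It is *tame* if $\|v_n\|$ is bounded and $v_n\in E_R$ for a fixed $R$. A *test sequence* is a finite sum of sequences $w_J(e)\wedge\eta$ with $\eta\in\Omega^\bullet_c(U)$.

Tame sequences and test sequences are admissible. From now on we pass to subsequences whenever this is needed for limits to exist.

**Proposition 3.2.** *An admissible sequence $v$ has a limit $v_\infty\in\bigoplus_JV_l\otimes\{\text{currents on }D_J\}$, characterized by*
$$
\lim_n\int_{X_{s_n}}v_n\wedge w_J(e)\wedge\eta=\int_{\mathbb T^l\times D_J}v_\infty\wedge e\wedge\eta.
$$
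*The current $v_\infty$ has order zero, and the following hold.*

1. *Passing to the limit commutes with $d$, with conjugation, and with multiplication by forms that are smooth on $U$ and bounded together with their differentials.*
2. *The limit of $w_J(e)\wedge\eta$ is $e\wedge\eta|_{D_J}$. So every $\alpha\in\mathcal A_c^{p,q}$ is the limit of a test sequence of type $(p,q)$.*
3. *On tame sequences, passing to the limit commutes with the type projections and with $*$, $\overline\partial^*$ and $\Delta$. The limit of a tame sequence is smooth.*

*Proof.* By Proposition 3.1(1) and a diagonal argument, the left side converges for all $\eta$ along a subsequence. For a fixed support, its limit is bounded by $C\sup_{D_J}|\eta|$.

Suppose that the pull-back of $\eta$ to $D_J$ is zero. Then $\eta=\eta'+d\eta''$, where the coefficients of $\eta'$ and $\eta''$ vanish along $D_J$. Indeed, $\eta$ is a sum of terms $h\beta$ and $dh\wedge\beta=d(h\beta)-h\,d\beta$ with $h|_{D_J}=0$. By Stokes' theorem, Proposition 3.1(1) and (2), and the bound on $dv_n$, the limit is then zero. So $v_\infty$ is well defined.

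Assertion (1) follows from Stokes' theorem and Proposition 3.1(2). Assertion (2) follows from Proposition 3.1(3).

For (3), the type components and Lefschetz components of a tame sequence are tame. Testing against $e$ and $\eta$ of pure type shows that limits preserve types. By (1) they commute with $L$. Since primitivity means $L^{m-k+1}u=0$, they preserve primitivity. Weil's formula now shows that they commute with $*$, and hence with $d^*$, $\overline\partial^*$ and $\Delta$. Finally, $\Delta^jv_\infty$ has order zero for every $j$, so $v_\infty$ is smooth by elliptic regularity. ∎

## 4. Main theorems

Consider the following property of a degeneration.

> $(\mathrm C_k)$ If $a$ and $b$ are admissible sequences of degrees $k$ and $2m-k$, and $a_\infty=0$, then $\int a_n\wedge b_n\to0$.

It does not depend on $\Omega$, because any two choices are quasi-isometric near $X_0$.

**Proposition 4.1.** *Let $k\le m-\sigma-1$ and assume $(\mathrm C_k)$. For $p+q=k$, the operator $\Delta_0^{p,q}$ has discrete spectrum, and $\lambda_j^{p,q}(s)\to\lambda_j^{p,q}(0)$ for every $j$.*

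*Proof.* *Step 1: limits preserve inner products.* Let $v,v'$ be tame of degree $k$, and let $\chi\in C_c^\infty(U)$. Choose a test sequence $w$ with $w_\infty=\chi v_\infty$. Then $\chi v-w$ is admissible with limit zero. By $(\mathrm C_k)$ and Proposition 3.2,
$$
\lim\int\chi v_n\wedge*\overline{v'_n}=\lim\int w_n\wedge*\overline{v'_n}=\int_{M_0}\chi v_\infty\wedge*\overline{v'_\infty}.
$$
If $\Sigma=\emptyset$, take $\chi=1$ near $X_0$. Otherwise use Corollary 2.1 to remove the cut-off. In both cases $v_\infty\in L^2$, and
$$
\lim\langle v_n,v'_n\rangle=\langle v_\infty,v'_\infty\rangle,\qquad\int_{\delta<r}|v_\infty|^2\le C_Rr^2\|v_\infty\|^2.\tag{4.1}
$$
Here $v_n\in E_R$, and the second statement is void when $\Sigma=\emptyset$.

*Step 2: limits of eigenforms.* Let $v_{j,n}$ be an orthonormal basis of $(p,q)$-eigenforms on $X_{s_n}$, ordered by eigenvalue. We may assume that $\lambda_j^{p,q}(s_n)\to\mu_j\in[0,\infty]$ for every $j$. When $\mu_j<\infty$, we may also assume that $v_{j,n}$ has a limit $v_j$. By (4.1) the $v_j$ are orthonormal, and $\Delta v_j=\mu_jv_j$.

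Only finitely many $\mu_j$ lie below a given $R$. Indeed, by interior elliptic estimates and the second part of (4.1), the corresponding $v_j$ form a relatively compact set in $L^2$.

We claim that $v_j$ lies in the domain of the Friedrichs extension. This is clear if $\Sigma=\emptyset$. Otherwise let $\chi_i$ vanish for $\delta\le e^{-2i}$, equal $1$ for $\delta\ge e^{-i}$, and be affine in $\log\delta$ in between. Summing (4.1) over dyadic shells gives $\int|d\chi_i|^2|v_j|^2\le C/i$. For a compactly supported real Lipschitz function $\chi$,
$$
\|\overline\partial(\chi v_j)\|^2+\|\overline\partial^{\,t}(\chi v_j)\|^2=\mu_j\|\chi v_j\|^2+\tfrac12\int|d\chi|^2|v_j|^2.
$$
Taking $\chi=\chi_i-\chi_{i'}$ shows that $\chi_iv_j$ is Cauchy in the form norm. So $v_j$ lies in the Friedrichs form domain, and it is an eigenvector of $\Delta_0^{p,q}$.

*Step 3: completeness.* Let $\alpha\in\mathcal A_c^{p,q}$ be the limit of a test sequence $w$ of type $(p,q)$. By Proposition 3.2, $\langle w_n,v_{j,n}\rangle\to\langle\alpha,v_j\rangle$. So for $R$ different from all the $\mu_j$,
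$$
(P_Rw)_\infty=\sum_{\mu_j<R}\langle\alpha,v_j\rangle v_j.
$$
Apply Proposition 1.1 with $b$ a test sequence. It shows that the left side tends to $\alpha$, as a current, when $R\to\infty$. Hence $\alpha$ lies in the closed span of the $v_j$.

Thus the $v_j$ form an orthonormal basis of eigenvectors of $\Delta_0^{p,q}$, and $\mu_j=\lambda_j^{p,q}(0)$. This value does not depend on the sequence $s_n$ or on the subsequences chosen. ∎

**Proposition 4.2.** *Every degeneration satisfies $(\mathrm C_k)$ for $0\le k\le m-\sigma-1$.*

*Proof.* We use induction on $m$. For $m=0$ the family is a finite union of discs, and $a_\infty=0$ says that the values of $a_n$ tend to zero. Let $m\ge1$. Choose $\Omega$ so that it induces the Fubini–Study form $\omega$ on the fibres. Since we may start from any subsequence, it is enough to find one along which $\int a_n\wedge b_n\to0$.

*Step 1: the case $k\le m-1$.* By Proposition 1.1 we may assume that $b$ is tame. Its degree is at least $m+1$, so $b_n=\omega\wedge b'_n$, where $b'_n=\Lambda(L\Lambda)^{-1}b_n$ is tame. By (1.2),
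$$
\int a_n\wedge b_n=\int\Phi_n(H)\,dH,\qquad\Phi_n(H)=\int_{X_{s_n}\cap H}a_n\wedge b'_n.
$$
By Proposition 1.2 we may assume that $\Phi_n\to\Phi$ in $L^1$ and almost everywhere. We show that $\Phi=0$.

Almost every $H$ is transverse to all the $D_J$ and to $\mathcal X\setminus X_0$, and contains no component of $S$. After shrinking the disc, $\mathcal Y=f^{-1}(H)$ is then a degeneration of dimension $m-1$. Its strata are the $D_J\cap H$, and its exceptional set $S\cap H$ has dimension $\max(\sigma-1,-1)$. By induction, $\mathcal Y$ satisfies $(\mathrm C_k)$. We construct its test sequences by restricting those of $\mathcal X$.

Exhaust $U$ by compact sets. For each of them, choose a countable family of smooth forms $\eta$ supported in it and uniformly dense among such forms. Let $e$ run over bases of the $V_l$. The forms $\xi_n=a_n\wedge w_J(e)\wedge\eta$ of degree $2m-2$ satisfy all the hypotheses of Proposition 1.2, because $a_\infty=0$. So along a subsequence, for almost every $H$ and all the chosen $J,e,\eta$,
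$$
\int_{X_{s_n}\cap H}a_n\wedge w_J(e)\wedge\eta\to0.\tag{4.2}
$$

By (1.2) and Fatou's lemma, almost every $H$ admits a further subsequence along which the restrictions of $a_n$ and $b'_n$ to $\mathcal Y$ are admissible. By (4.2), the restriction of $a$ has limit zero. Property $(\mathrm C_k)$ for $\mathcal Y$ gives $\Phi_n(H)\to0$ along this subsequence. Hence $\Phi(H)=0$.

*Step 2: the case $k=m$.* Here $\Sigma=\emptyset$, so $M_0$ is compact. By Step 1 and Proposition 4.1, the eigenvalues converge to those of $\mathcal A$ in degrees below $m$. Applying $*$ gives the same in degrees above $m$.

For every $R$, the alternating sum of the numbers of eigenvalues at most $R$ on $X_s$ is the Euler characteristic $\chi(X_s)$. The corresponding sum for $\mathcal A$ is $\sum_J(-1)^l(l+1)\chi(D_J)$. These two numbers agree, by A'Campo's formula [AC] and inclusion–exclusion:
$$
\chi(X_s)=\sum_i\chi\Big(D_i\setminus\bigcup_{j\ne i}D_j\Big)=\sum_i\sum_{J\ni i}(-1)^{|J|-1}\chi(D_J).
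$$
Therefore the eigenvalues on $m$-forms also converge, with multiplicity, to the eigenvalues $\mu_j$ of $\Delta$ on $\mathcal A^m$.

Let $v_{j,n}$ be an orthonormal basis of eigenforms of degree $m$, with limits $v_j$. Then $\Delta v_j=\mu_jv_j$. For an admissible sequence $u$ of degree $m$, put $c_j(u)=\lim\langle u_n,v_{j,n}\rangle$. By Proposition 1.1,
$$
\sum_{\mu_j<R}c_j(u)\,v_j\longrightarrow u_\infty\qquad\text{as currents, when }R\to\infty.
$$
Projecting on the eigenspace of $\mathcal A^m$ for an eigenvalue $\mu$, we see that the $\mu$-component of $u_\infty$ is $\sum_{\mu_j=\mu}c_j(u)v_j$.

Letting $u$ run over the test sequences shows that the $v_j$ with $\mu_j=\mu$ span this eigenspace. Their number equals its dimension, so they are linearly independent. Now take $u=a$. Since $a_\infty=0$, all the $c_j(a)$ vanish. So $\|P_Ra_n\|\to0$ for every $R$, and Proposition 1.1 gives $(\mathrm C_m)$. ∎

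*Proof of Theorem 0.1.* For $p+q\le m-\sigma-1$, discreteness and convergence follow from Propositions 4.1 and 4.2.

Let $v_j$ be the basis constructed in Proposition 4.1. The form $\overline\partial^{\,t}v_j$ is the limit of the tame sequence $\overline\partial^*v_{j,n}$, which has lower degree. By Steps 1 and 2 of that proposition, both $v_j$ and $\overline\partial^{\,t}v_j$ lie in the Friedrichs form domain. This domain is contained in $\mathcal D(\overline\partial_{\min})\cap\mathcal D(\overline\partial^{\,t}_{\min})$. Moreover,
$$
\overline\partial^{\,t}\overline\partial v_j=\mu_jv_j-\overline\partial\,\overline\partial^{\,t}v_j\in L^2.
$$
So $v_j$ is an eigenvector of $\Delta_{\rm rel}$ with eigenvalue $\mu_j$. Since the $v_j$ form a basis, $\Delta_{\rm rel}=\Delta^{\mathcal F}$.

The case $p+q\ge m+\sigma+1$ follows by applying $u\mapsto*\bar u$. ∎

*Proof of Theorem 0.2.* By Theorem 0.1, for $p+q\ne m$ we have $\widehat\Delta_0^{p,q}=\Delta_0^{p,q}$ and the eigenvalues converge.

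Fix $p$, and let $N_s^{p,q}(R)$ be the number of eigenvalues $\lambda_j^{p,q}(s)\le R$. Then
$$
\sum_q(-1)^qN_s^{p,q}(R)=\chi(X_s,\Omega^p),\tag{4.3}
$$
and the right side does not depend on $s\ne0$. For $R$ outside a discrete set, every term with $q\ne m-p$ is constant for small $s$. So the same is true of $N_s^{p,m-p}(R)$. Its limiting value is a step function of $R$. The jump at $\mu>0$ is determined by the requirement that the alternating sum over $q$ of the multiplicities of $\mu$ be zero.

The operators $\widehat\Delta_0^{p,q}$, $0\le q\le m$, are the Laplacians of a Hilbert complex, and they are discrete for $q\neq m-p$. Hence the positive spectrum of $\widehat\Delta_0^{p,m-p}$ is discrete, and its multiplicities satisfy the same alternating relation. The jumps are therefore exactly these multiplicities. For $m\ge1$ there are infinitely many positive eigenvalues, so every $\lambda_j^{p,m-p}(s)$ has a finite limit. ∎

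## 5. Applications

### 5.1 Semistable degenerations

When $\Sigma=\emptyset$ the ambient form $\Omega$ is not needed, because it served only for Corollary 2.1. So the proof applies to any Kähler form on $\mathcal X$.

**Corollary 5.1.** *Let $\mathcal X$ be a projective semistable degeneration with any Kähler metric. In every bidegree, the spectrum of $\Delta_{\overline\partial,p,q}$ on $X_s$ converges, with multiplicities, to*
$$
\bigsqcup_J\ \bigsqcup_{a+b=|J|-1}\operatorname{Spec}\Delta_{\overline\partial,\,p-a,\,q-b}(D_J).
$$

By the semistable reduction theorem [KKMS], every projective degeneration has such a model after a base change. The kernel of the limiting operator is the first page of Steenbrink's weight spectral sequence [St].

**Remark 5.1.** The range in Theorem 0.1 cannot be enlarged. Take a semistable family embedded in $\mathbb{CP}^N\times\mathbb D$ that has a stratum $D_J$ of dimension $\sigma$, with $0\le\sigma<m$, and declare $S=D_J$. Removing a submanifold of real codimension at least two does not change the Friedrichs extension. So (0.1) merely loses the terms that belong to strata contained in $D_J$. By Corollary 5.1, the spectrum of the functions on $D_J$ does occur in the true limit in degree $m-\sigma$.

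### 5.2 Smoothings of isolated singularities

**Corollary 5.2.** *Let $V\subset\mathbb{CP}^N$ be an irreducible $m$-dimensional variety with isolated singularities. Let $X_s\subset\mathbb{CP}^N$ be a flat smoothing of $V$, with the Fubini–Study metric.*

1. *In every bidegree the eigenvalues of $X_s$ converge. The positive limits form the positive spectrum of the Pardon–Stern Laplacian of $\operatorname{reg}(V)$, so they do not depend on the smoothing.*
2. *On the canonical bundle, the positive limits form the positive spectrum of $\overline\partial^{\,t}_{m,0,\min}\circ\overline\partial_{m,0,\max}$.*
3. *For $k\ne m$, exactly $\dim IH^k(V)-b_k(X_s)$ positive eigenvalues on $k$-forms tend to zero.*

*Proof.* Apply Theorem 0.2 with $S=\operatorname{sing}(V)$. The only stratum is $\operatorname{reg}(V)$, which gives (1) and (2).

For (3), let $k<m$. By Theorem 0.1, the number of eigenvalues on $k$-forms with limit zero is $\sum_{p+q=k}\dim\ker\Delta_{{\rm rel},p,q}$. Since the spectra are discrete, these kernels are the cohomology groups of $\overline\partial_{\min}$. By [PS, Theorem A], which relies on [Oh], their sum over $p+q=k<m$ is isomorphic to $IH^k(V)$. Exactly $b_k(X_s)$ of these eigenvalues are identically zero. The case $k>m$ follows by duality. ∎

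Thus, among the closed extensions on the canonical bundle studied in [Be1], the maximal one describes the limit of any smoothing of $V$.

## References

[AC] N. A'Campo, La fonction zêta d'une monodromie, *Comment. Math. Helv.* 50 (1975).

[AT] C. Anné, J. Takahashi, Partial collapsing and the spectrum of the Hodge–de Rham operator, *Anal. PDE* 8 (2015).

[Be1] F. Bei, Degenerating Hermitian metrics and spectral geometry of the canonical bundle, arXiv:1607.00289.

[Be2] F. Bei, Degenerating Hermitian metrics, canonical bundle and spectral convergence, arXiv:1912.06596.

[BL] J. Brüning, M. Lesch, Hilbert complexes, *J. Funct. Anal.* 108 (1992).

[Ca] J. Cao, Asymptotics of small eigenvalues on degenerations of Kähler manifolds, arXiv:2605.08023.

[CGM] J. Cheeger, M. Goresky, R. MacPherson, $L^2$-cohomology and intersection homology of singular algebraic varieties, *Ann. of Math. Stud.* 102 (1982).

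[DY] X. Dai, K.-I. Yoshikawa, Degeneration of Riemann surfaces and small eigenvalues of the Laplacian, arXiv:2509.06151.

[De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book.

[DF] H. Donnelly, C. Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, *Ann. of Math.* 118 (1983).

[FF] H. Federer, W. Fleming, Normal and integral currents, *Ann. of Math.* 72 (1960).

[GL] D. Grieser, M. Lesch, On the $L^2$-Stokes theorem and Hodge theory for singular algebraic varieties, arXiv:math/9902062.

[JW] L. Ji, R. Wentworth, Spectral convergence on degenerating surfaces, *Duke Math. J.* 66 (1992).

[KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, Springer, 1973.

[LT] P. Li, G. Tian, On the heat kernel of the Bergmann metric on algebraic varieties, *J. Amer. Math. Soc.* 8 (1995).

[Mu] F. Murat, Compacité par compensation, *Ann. Scuola Norm. Sup. Pisa* 5 (1978).

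[Oh] T. Ohsawa, Cheeger–Goreski–MacPherson's conjecture for the varieties with isolated singularities, *Math. Z.* 206 (1991).

[PS] W. Pardon, M. Stern, Pure Hodge structure on the $L_2$-cohomology of varieties with isolated singularities, *J. Reine Angew. Math.* 533 (2001).

[Pr] P. Price, A monotonicity formula for Yang–Mills fields, *Manuscripta Math.* 43 (1983).

[St] J. Steenbrink, Limits of Hodge structures, *Invent. Math.* 31 (1976).

[Wh] H. Whitney, *Geometric Integration Theory*, Princeton University Press, 1957.

[Yo] K.-I. Yoshikawa, Degeneration of algebraic manifolds and the spectrum of Laplacian, *Nagoya Math. J.* 146 (1997).
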